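\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Pp}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\FF}{\mathbb F}

\title{Koszulness of Orlik-Solomon algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It is an old problem to recognize from a matroid whether its Orlik-Solomon
algebra is Koszul. We prove that no algorithm does this, over any field of
coefficients, even for matroids of rank three that are representable over
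finite fields. The main tool is a completion theorem: a configuration of points
and lines over a finite field can be enlarged to a matroid without creating
any new obstruction to Koszulness in the characteristic of that field.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Koszul property of Orlik-Solomon (OS)
algebras. The OS algebra $A(M)$ of a simple matroid $M$ over a field $k$ is the
exterior algebra on the points of $M$ modulo the boundaries of the dependent
sets. It is Koszul if $k$ has a linear free resolution over it. When $M$ comes
from a complex hyperplane arrangement, $A(M)$ is the cohomology of the
complement \cite{OT}, and Koszulness over $\mathbb Q$ means that the complement
is a rational $K[\pi,1]$ \cite{PY}.

A combinatorial description of the matroids with Koszul OS algebra has been
sought from two sides. A Koszul algebra is quadratic, and this gives necessary
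conditions: $M$ has to be line-closed by a theorem of Falk \cite{Fa}, and it
has to satisfy the stronger condition of 3-independence found by Denham and
Yuzvinsky \cite{DY}. The classical sufficient condition is supersolvability.
Shelton and Yuzvinsky \cite{SY} asked whether it is also necessary, as it
turned out to be for graphic matroids \cite{SS} and several other classes.

Le, Lowen and McCullough \cite{LLM} have recently answered that question in the
negative, by constructions based on modular flats. They stress that the
difficulty in the subject is the lack of a finite test for Koszulness. For
general quadratic algebras this difficulty is well documented. Roos \cite{Ro}
showed that the resolution of $k$ can stay linear for arbitrarily many steps and
then fail, and Anick \cite{An2} showed that in characteristic zero no algorithm
decides whether a set of quadratic relations in a free algebra is strongly
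free. Both results depend on the freedom to choose the relations. A matroid
does not offer this freedom, since any two of its points span a line and every
line imposes its own relations.

Here we prove that the description sought does not exist, if it is to be
checkable by an algorithm. For every prime $p$ and every Turing machine we
construct a set of points in a finite projective plane of characteristic $p$
whose OS algebra, in characteristic $0$ or $p$, is Koszul exactly when the
machine does not halt (Theorem~\ref{main}). Thus Koszulness of OS algebras is
undecidable over every field, already in rank three. Moreover the Koszul
examples cannot be enumerated, so no effective list of constructions produces
all of them. Our matroids are not representable over $\mathbb C$, and the
problem restricted to complex arrangements stays open.

The proof passes through configurations, in which only some pairs of points are
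joined by lines. These are flexible enough to simulate a machine. To turn a
configuration into a matroid we place it in a very large finite plane and add
all the points that lie on none of its lines. This adds a great number of
relations, and the heart of the paper is the proof that they are harmless
(Theorem~\ref{completion}). The reason is that in characteristic $p$ the lines
of the plane span a small and rigid space of functions.

Section 2 introduces the defect, a power series that measures the failure of
Koszulness. Section 3 studies the functions spanned by the lines of a finite
plane, and Section 4 applies the results to prove the completion theorem. In
Section 5 we construct configurations whose defects detect the solutions of
certain linear equations. In Section 6 we encode Turing machines in these
equations and deduce the main theorem.

\section{Presentations and defects}

Fix a field $k$. We identify $\Lambda^2V$ with the span of the commutators
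$[u,v]=u\otimes v-v\otimes u$. A {\em presentation} is a pair $\Pp=(V,R)$ where
$V$ is a finite-dimensional space and $R$ is a subspace of $\Lambda^2V$. It
defines a graded Lie algebra $\g(\Pp)$ with generators $V$ and relations $R$.
Let $U=U(\Pp)$ be the enveloping algebra and $H_U$ its Hilbert series. The
{\em defect} of $\Pp$ is
$$\delta(\Pp)=1-(\dim V)t+(\dim R)t^2-H_U(t)^{-1}.$$
It does not change when $k$ is extended. We write $\delta\preceq\delta'$ if
$(1-at-\delta)^{-1}\leq(1-at-\delta')^{-1}$ coefficientwise for all large
integers $a$. This is a partial order. The first two lemmas restate familiar
facts about strongly free sets \cite{An1} in a form suited to our purpose.

\begin{lemma}\label{order}
\begin{enumerate}
\item If $V'\subset V$ and $R'\subset R\cap\Lambda^2V'$ then
$0\preceq\delta(V',R')\preceq\delta(V,R)$.
\item Let $V$ be graded by weights, and call the component of highest weight of
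a tensor its initial form. If a subspace $R^*\subset\Lambda^2V$ contains the
initial forms of all elements of $R$ then
$\delta(V,R)\preceq\delta(V,R^*)$.
\item If $R$ is spanned by integral tensors and has the same dimension over
$\mathbb Q$ and over $\FF_p$ then $\delta_{\mathbb Q}\preceq\delta_{\FF_p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The series $(1-at-\delta)^{-1}$ is the Hilbert series of the free product of
$U$ with a free algebra on $a-\dim V$ generators of degree 1 and $\dim R$
generators of degree 2. For fixed $\dim V$ and $\dim R$ it therefore increases
with $H_U$. This gives (3).

For (1), let $B$ be the free product of $U(V',R')$ with the free algebra on a
complement of $V'$. Then $U=B/(r_1,\ldots,r_s)$ where $s=\dim R/R'$. If $U$ is
lifted to a graded subspace of $B$, the products
$u_0r_{i_1}u_1\cdots r_{i_l}u_l$ with $u_j\in U$ span $B$. Hence
$H_B\leq H_{U*k\langle r_1,\ldots,r_s\rangle}$, which is Anick's inequality.
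It gives the second inequality of (1), and the first one is the case of the
zero subpresentation.

For (2), the span $R^{\rm in}$ of the initial forms has the same dimension as
$R$ and lies in the initial ideal of $(R)$. So
$\delta(V,R)\preceq\delta(V,R^{\rm in})$, and (1) applies.
\end{proof}

Call a subspace $V'\subset V$ {\em free} if the free Lie algebra
$\mathbb L(V')$ embeds in $\g(\Pp)$. An enveloping algebra is a free module
over the enveloping algebra of any subalgebra, so in this case the
multiplication $U\otimes V'\to U$ is injective.

Given a space $T$ and a subspace $S\subset V\otimes T$, let $[S]$ be the
corresponding space of commutators and put
$\Pp[T,S]=(V\oplus T,R\oplus[S])$. We call this an {\em extension} of $\Pp$.
Its {\em structure map} is
$$U\otimes S\to U\otimes T,\qquad u\otimes v\otimes\tau\mapsto uv\otimes\tau.$$

\begin{lemma}\label{extension}
Let $K$ and $N$ be the kernel and the cokernel of the structure map. Then
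$\g(\Pp[T,S])=\mathbb L(N)\rtimes\g(\Pp)$, the subspace $T$ is free in it, and
$$\delta(\Pp[T,S])=\delta(\Pp)+H_K/H_U.$$
We have $K=0$ if $S\subset\bigoplus_\tau V_\tau\otimes\tau$, where $\tau$ runs
through a basis of $T$ and each $V_\tau\subset V$ is free.
\end{lemma}
\begin{proof}
The two Lie algebras have the same universal property. The enveloping algebra
of the semidirect product has Hilbert series $H_U/(1-H_N)$, and
$H_N=H_U\cdot((\dim T)t-(\dim S)t^2)+H_K$. This gives the formula. The last
claim is checked one coordinate $\tau$ at a time.
\end{proof}

Now let $M$ be a simple matroid of rank 3 on a set $P$. We identify the points
with the basis vectors of $k^P$. Let $\one$ be the sum of all the points and
$\sigma_L$ the sum of the points of a line $L$, and let $R_L$ be spanned by the
$[b,\sigma_L]$ with $b\in L$. Elements of $\Lambda^2k^P$ are alternating
functions $r(x,y)$ on $P$, and $\bigoplus_LR_L$ consists of those for which
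$$r(x,y)+r(y,z)=r(x,z)\quad\text{whenever $x,y,z$ are collinear.}$$
We call them {\em cocycles}. Put $V=k^P/k\one$. The kernel of
$\Lambda^2k^P\to\Lambda^2V$ consists of the {\em coboundaries} $f(y)-f(x)$.
Let $R\subset\Lambda^2V$ be the space of cocycles modulo coboundaries; its
dimension does not depend on $k$. Put $\Pp(M)=(V,R)$ and
$\delta(M)=\delta(\Pp(M))$. The Lie algebra so defined is Kohno's holonomy Lie
algebra \cite{Ko} modulo the central element $\one$.

\begin{lemma}\label{koszul}
The algebra $A(M)$ is Koszul if and only if $\delta(M)=0$.
\end{lemma}
\begin{proof}
We use the basic facts of Koszul duality \cite{PP}. The algebra $A(M)$ is the
graded tensor product of an exterior algebra on one generator and the
subalgebra $\bar A$ generated by the differences $e_x-e_y$ of the generators.
So $A(M)$ is Koszul if and only if $\bar A$ is. We have $\bar A_1=V^*$ and
$\bar A_3=0$. The quadratic relations of $\bar A$ in $\Lambda V^*$ are the
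products $(e_y-e_x)(e_z-e_x)$ for collinear $x,y,z$, whence $\bar A_2=R^*$ and
the quadratic dual of $\bar A$ is $U$. If $\bar A$ is Koszul then
$H_U(t)H_{\bar A}(-t)=1$, that is, $\delta=0$. Conversely, if $\delta=0$ then
the first map of the exact sequence
$U\otimes R\to U\otimes V\to U\to k\to0$ is injective, by comparison of Hilbert
series. So $U$ is Koszul, and its quadratic dual is Koszul and vanishes in
degree 3. This dual is therefore $\bar A$.
\end{proof}

\begin{definition}
A {\em configuration} $\K$ consists of a finite nonempty set $P_0$ of points
and a list of distinct lines $\ell_1,\ldots,\ell_m$ in a projective plane, such
that each listed line contains at least two of the points and each point is on
a listed line. We put $\Pp(\K)=(k^{P_0},\bigoplus_jR_{\ell_j})$ and
$\delta(\K)=\delta(\Pp(\K))$.
\end{definition}

Lines that are not listed impose no relations. Lie algebras of this kind were
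studied by L\"ofwall \cite{Lo}. Let $\g_j$ be the Lie algebra of the single
line $\ell_j$, and write $\sigma_j=\sigma_{\ell_j}$. The element $\sigma_j$ is
central in $\g_j$, and the quotient by it is a free Lie algebra.

\begin{lemma}\label{retract}
Each $\g_j$ is a retract of $\g(\Pp(\K))$. A collinear subset of $P_0$ spans a
free subspace unless it is one of the sets $\ell_j\cap P_0$.
\end{lemma}
\begin{proof}
Send all the points off a line $L$ to zero. This kills the relations of every
listed line other than $L$. If $L=\ell_j$, divide further by $\sigma_j$ to get
the second claim.
\end{proof}

\section{The code of lines}

We begin with a fact about tensors. Let $W=W_0\otimes\cdots\otimes W_{h-1}$,
where each $W_i$ is finite-dimensional and has pairwise non-proportional
nonzero vectors $w_{i1},\ldots,w_{im}$. The indices $i$ are called {\em slots}.
For a fixed $j$, complete each $w_{ij}$ to a basis of $W_i$. The products of
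basis vectors are the {\em $j$-monomials}, and the {\em support} of a
$j$-monomial is the set of slots where its factor is not $w_{ij}$. Let $O_j(d)$
be spanned by the $j$-monomials whose supports have fewer than $d$ elements.
This space does not depend on the bases.

A {\em probe} is a functional $\alpha=\alpha_0\otimes\cdots\otimes\alpha_{h-1}$
on $W$. It {\em kills $j$ in slot $i$} if $\alpha_i(w_{ij})=0$. It has {\em
type} $(d_1,\ldots,d_m)$ if one can choose $\sum d_j$ different slots so that
it kills each $j$ in its own $d_j$ of them.

Let $\mu$ be a $j$-monomial with support $I$. A {\em selector} of $\mu$ is a
probe that consists of the coordinate functionals of $\mu$ in the slots of $I$
and satisfies $\alpha_i(w_{ij})=1$ elsewhere. It takes the value 1 on $\mu$ and
vanishes on every other $j$-monomial whose support does not properly contain
$I$. It kills $j$ in the slots of $I$, and in each of the other slots it can be
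made to kill one prescribed index different from $j$.

\begin{lemma}\label{tensor}
Let $d_j\geq0$ and $h>2\sum d_j$. The sum $\sum_jO_j(d_j)$ is direct, and it is
the common kernel of the probes of type $(d_1,\ldots,d_m)$.
\end{lemma}
\begin{proof}
Suppose that $\sum c_j=0$ with $c_j\in O_j(d_j)$ and, say, $c_1\neq0$. Take a
monomial of $c_1$ with maximal support and a selector of it that kills each
$j\neq1$ in $d_j$ slots. Applying this selector gives a contradiction.

The probes of the given type clearly vanish on the sum. For the converse we use
induction on $\sum d_j$, the case $\sum d_j=0$ being trivial. Let $c$ be in the
common kernel. We may assume $d_1>0$. Put $d'_1=d_1-1$ and $d'_j=d_j$ for
$j>1$, and let $\pi_i$ be the reduction modulo $w_{i1}$ in slot $i$. By
induction, applied to the other $h-1$ slots,
$$\pi_ic=\sum_jc_{ij},\qquad c_{ij}\in(W_i/kw_{i1})\otimes O_j(d'_j).$$
Directness for $h-2$ slots gives $\pi_{i'}c_{ij}=\pi_ic_{i'j}$. Hence for each
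$j$ there is a tensor $c_j$ with $\pi_ic_j=c_{ij}$ for all $i$, as one sees by
writing everything in 1-monomials. It is unique modulo $O_1(1)$. We have
$c-\sum c_j\in O_1(1)$ and $c_1\in O_1(d_1)$.

For $j>1$ use bases that contain both $w_{i1}$ and $w_{ij}$, and choose $c_j$
without the term $\bigotimes w_{i1}$. Each monomial of $c_j$ survives some
$\pi_i$, so at most $d_j$ of its factors differ from the $w_{ij}$. In
particular it has a factor $w_{i'j}$. It then survives $\pi_{i'}$, which shows
that it lies in $O_j(d_j)$.
\end{proof}

In the rest of this section and in the next one, $k=\FF_q$ with $q=p^h$. For a
space $F$ over $k$ let $S(F)$ be the space of forms of degree $p-1$ on $F$. Let
$\C(F)$ be spanned by the products $f_0f_1^p\cdots f_{h-1}^{p^{h-1}}$ with
$f_i\in S(F)$. These have degree $q-1$, so they are functions on the projective
space of $F$. We need the following classical facts (see \cite[Chapter 5]{AK}
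and \cite{BS}).

\begin{enumerate}
\item[(C1)] The space $\C(F)$ is the tensor product of the $h$ Frobenius twists
of $S(F)$. Indeed, different products of monomials are different monomials with
exponents less than $q$. In other words, a sum of products
$\prod f_i(v_i)^{p^i}$ vanishes on $F^h$ if it vanishes on the diagonal.
\item[(C2)] We identify $S(F)^*$ with ${\rm Sym}^{p-1}F$ so that
$v_1\cdots v_{p-1}$ takes the value $\prod\lambda(v_s)$ on $\lambda^{p-1}$.
Then (C1), applied to $F^*$, shows that the powers $\lambda^{q-1}$ of linear
forms span $\C(F)$.
\item[(C3)] On a projective line these powers are the functions $1-\one_x$,
where $\one_x$ is the indicator of a point. So the values of an element of
$\C(F)$ add up to zero. It follows that an element which is constant outside a
proper subset $D$ is a combination of the $1-\one_x$ with $x\in D$.
\item[(C4)] A nonzero $k$-valued polynomial function of degree at most $4(p-1)$
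on a vector space over $\FF_p$ is nonzero on a fraction at least $p^{-4}$ of
the space. This is the minimum distance of a Reed-Muller code.
\end{enumerate}

Now let $F=k^3$ and $\C=\C(F)$. Fix distinct lines $\ell_1,\ldots,\ell_m$ of
the projective plane, with equations $\lambda_j=0$, and assume $m\geq1$ and
$h\geq10(m+1)^2$. Let $P'$ be the set of points on none of these lines. Call
the other lines {\em ordinary}. An ordinary line is {\em generic} if it meets
the $\ell_j$ in $m$ different points. Below, ``almost all'' means all but a
fraction at most $4m^2/q$, which is less than $p^{-4}$.

We apply Lemma~\ref{tensor} to $\C$ with $w_{ij}=\lambda_j^{p-1}$ and put
$O(d)=\sum_jO_j(d)$. For an ordinary line $L$ the same definitions give
subspaces $O_j^L(d)$ and $O^L(d)$ of $\C(L)$, and Lemma~\ref{tensor} applies to
them if $L$ is generic. By (C3), $O^L(1)$ consists of the elements of $\C(L)$
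that are constant on $L\cap P'$.

\begin{lemma}\label{test}
Label some of the slots, each with one index $j$, and call a probe adapted if
it kills $j$ in every slot labelled $j$. Let $c\in\C$ and $x\in P'$. If for
every line $L$ through $x$ the adapted probes of $\C(L)$ vanish on $c|_L$, then
the adapted probes of $\C$ vanish on $c$.
\end{lemma}
\begin{proof}
The functionals on $S(F)$ that kill $\lambda_j^{p-1}$ are spanned by the
products $x^au^{p-1-a}$ with $\lambda_j(u)=0$ and $a<p-1$. All functionals are
spanned by the powers $u^{p-1}$. So it suffices to treat a probe whose factors
$\alpha_i$ have these forms. Then $\alpha_i$ is a product of vectors on one
line $\nu_i=0$ through $x$. Using the cross product $F^*\times F^*\to F$ we can
write $\alpha_i=a_i(\nu_i)$, where
$$a_i(\nu)=(\nu\times\mu_{i1})\cdots(\nu\times\mu_{i,p-1})$$
and $\mu_{i1}$ is a multiple of $\lambda_j$ if slot $i$ is labelled $j$. For
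every nonzero $\nu\in x^\perp$ the $a_i(\nu)$ form an adapted probe on the line
$\nu=0$. Thus the value of the probe with factors $a_i(\nu'_i)$ on $c$,
regarded as a function of $(\nu'_i)\in(x^\perp)^h$, vanishes on the diagonal.
By (C1) it vanishes identically.
\end{proof}

For each $j$ choose coordinates $y=(y_1,y_2)$ on the affine plane complementary
to $\ell_j$, which we call chart $j$. For $1\leq d<p$ let $J_{jid}$ be the
space of functions $f^{p^i}$ on chart $j$, where $f$ is homogeneous of degree
$d$. On this chart, $O_j(2)$ is the direct sum of the constants and these
spaces. Define $J_{jip}$ in the same way, with $f$ a combination of the
monomials $y_1^ay_2^{p-a}$, $0<a<p$.

\begin{lemma}\label{constants}
\begin{enumerate}
\item The elements of $\C$ that are constant on $P'$ form $O(1)$.
\item The space $\bigoplus_{j,i}J_{jip}$ embeds in $Q=k^{P'}/(\C|_{P'})$.
\end{enumerate}
\end{lemma}
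\begin{proof}
Let $d$ be 1 or 2. By Lemmas \ref{test} and \ref{tensor}, if $c|_L\in O^L(d)$
for all ordinary $L$ then $c\in O(d)$. The case $d=1$ gives (1).

Suppose that $c=\sum\phi_j$ on $P'$, with $c\in\C$ and
$\phi_j\in\sum_iJ_{jip}$. On a line of chart $j$ with parameter $s$, the
function $\phi_j$ is a combination of the powers $s^{ap^i}$ with $a\leq p$. So
it is given by an element of $O_j^L(2)$. It follows that $c|_L\in O^L(2)$ for
all ordinary $L$, whence $c=\sum c_j$ with $c_j\in O_j(2)$. On a generic line
the sum of the $O^L_j(2)$ is direct, so each $\phi_j-c_j$ is constant on the
part of the line in chart $j$. The generic lines through a point of $P'$ cover
almost all of the chart. By (C4), $\phi_j-c_j$ is constant. The monomials of
the spaces $J_{jid}$, for fixed $j$ and $d\leq p$, are distinct and have
exponents less than $q$. Hence all the components of $\phi_j$ are zero.
\end{proof}

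Statement (1) is also a consequence of the much stronger results of Sz\H onyi
and Weiner \cite{SW} on words of small weight. It allows us to regard
$T=\C/O(1)$ as a space of functions on $P'$ modulo constants. By (C2), this is
the space spanned by the indicators of lines. It contains
$$J=O(2)/O(1)=J_1\oplus\cdots\oplus J_{p-1},\qquad
J_d=\bigoplus_{j,i}J_{jid}.$$
An element of $\Lambda^2T$ is an alternating function on $P'$ modulo
coboundaries. Our aim is to find the cocycles among them.

\begin{lemma}\label{lowdegree}
Every cocycle $\rho\in\Lambda^2T$ lies in $\Lambda^2J$.
\end{lemma}
\begin{proof}
Lift $\rho$ to $\C\otimes\C$. For an ordinary line $L$ it is a coboundary on
$L\cap P'$, so
\begin{equation}\label{online}
\rho|_L\in O^L(1)\otimes\C(L)+\C(L)\otimes O^L(1).
\end{equation}
We first prove the following assertion.

\smallskip
$(*)$ {\em Let $i_1,\ldots,i_m,i'_1,\ldots,i'_m$ be different slots. Suppose
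that, for each $j$, the probe $\beta$ kills $j$ in slot $i'_j$, and the probe
$\alpha$ kills $j$ in slot $i_j$ and also in some slot outside
$\{i_1,\ldots,i_m\}$. Then $\rho(\alpha,\beta)=0$.}
\smallskip

Let $\tilde\rho\in\C\otimes\C$ be obtained from $\rho$ by interchanging the two
factors in every slot outside $\{i_1,\ldots,i_m\}$. Then
$\rho(\alpha,\beta)=\tilde\rho(\tilde\alpha,\tilde\beta)$, where the probes
have undergone the same interchange. Label the slots $i_j$ and $i'_j$ with $j$.
The probe $\tilde\alpha$ is adapted, and $\tilde\beta$ kills each $j$ in some
slot.

Evaluation at $x\in P'$ is the probe with all factors $x^{p-1}$. If $\gamma$ is
an adapted probe on a line $L$ through $x$, then $\tilde\rho(\gamma,x)$ is the
value of $\rho$ on two probes of $\C(L)$ that both vanish on $O^L(1)$. This is
zero by \eqref{online}. Lemma~\ref{test} now gives
$\tilde\rho(\tilde\alpha,x)=0$ for every $x\in P'$. By Lemma~\ref{constants},
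$\tilde\rho(\tilde\alpha,\cdot)\in O(1)$, and $\tilde\beta$ vanishes on this
space. This proves $(*)$.

If $\alpha$ has type $(m+1,\ldots,m+1)$ and $\beta$ has type $(1,\ldots,1)$
then slots as in $(*)$ can be chosen. By Lemma~\ref{tensor} the two families of
probes span the annihilators of $O(m+1)$ and of $O(1)$. Thus
$\rho\in(O(m+1)/O(1))\otimes T$, and by antisymmetry the second factor can be
replaced by $O(m+1)/O(1)$ too. So $\rho$ is a combination of terms
$\mu\otimes\mu'$, where $\mu$ is a $j$-monomial, $\mu'$ is a $j'$-monomial, and
their supports $I,I'$ are nonempty with at most $m$ elements.

Suppose a term with $|I|\geq2$ occurs. We may take $(I,I')$ maximal among the
terms with the same $j,j'$. Choose selectors $\alpha$ of $\mu$ and $\beta$ of
$\mu'$ that kill each index other than $j$, respectively $j'$, in $m+1$ slots,
all these slots being different and outside $I\cup I'$. Then
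$\rho(\alpha,\beta)$ is the coefficient of $\mu\otimes\mu'$. On the other hand
$(*)$ applies, with any $i'_{j'}\in I'$ and any $i_j\in I$ different from it.
This contradiction shows that $\rho\in J\otimes T$, and the lemma follows.
\end{proof}

For a polynomial $g(y)$ of degree at most $p-2$ on an affine plane put
$$\kappa_g(x,y)=\det(x,y)\int_0^1g(x+s(y-x))\,ds.$$
The formal integral makes sense in characteristic $p$. This is the integral of
$g\cdot(y_1dy_2-y_2dy_1)$ from $x$ to $y$, so it is a cocycle.

\begin{proposition}\label{cocycles}
Every cocycle $\rho\in\Lambda^2T$ has the form
$\sum_{j,i}(\kappa_{g_{ji}})^{p^i}$, where $g_{ji}$ is a polynomial of degree
at most $p-2$ on chart $j$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lowdegree}, $\rho$ is a sum of blocks lying in the spaces
$J_{ji}\otimes J_{j'i'}$, where $J_{ji}=\bigoplus_{d<p}J_{jid}$. The space
$O^L(2)/O^L(1)$ of a generic line has the same kind of direct decomposition.
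So by \eqref{online} each block restricts to zero on $L$, modulo the terms that
are constant in one variable.

Suppose a block with $(j,i)\neq(j',i')$ is nonzero. Take a nonzero part
$\phi(x,y)\in J_{jid}\otimes J_{j'i'd'}$ of it with $d+d'$ maximal. If a
generic line is parametrized by $s$ and $s'$ in the two charts, with direction
vectors $v$ and $v'$, then $\phi(v,v')$ is the coefficient of
$s^{dp^i}\otimes(s')^{d'p^{i'}}$ in the restriction of the block. So
$\phi(v,v')=0$. If $j\neq j'$ this holds for almost all pairs $(v,v')$, and
(C4) gives $\phi=0$. If $j=j'$ we get $\phi(v,v)=0$ for all $v$ in the same
way. Since $i\neq i'$, different monomials of $\phi$ stay different on the
diagonal, and again $\phi=0$. So only the diagonal blocks occur.

A diagonal block is $\kappa^{p^i}$, where $\kappa(x,y)$ is an alternating
polynomial of degree at most $p-1$ in each argument and $\kappa(0,y)=0$. The
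polynomial
$$\kappa(x,x+sv)+\kappa(x+sv,x+s'v)-\kappa(x,x+s'v)$$
vanishes when the line $x+kv$ is generic, and hence identically by (C4). Let
$\omega$ be the 1-form obtained by differentiating $\kappa(x,y)$ in $y$ at
$y=x$. On every line, $\kappa$ is the increment of a primitive of $\omega$ of
degree at most $p-1$. As $\kappa(0,y)=0$, the form $\omega$ vanishes on the
lines through the origin, so $\omega=g\cdot(y_1dy_2-y_2dy_1)$. If $g\neq0$, its
restriction to a suitable line has degree $\deg g$. Thus $\deg g\leq p-2$ and
$\kappa=\kappa_g$.
\end{proof}

\section{Completion of a configuration}

Let $\K$ be a configuration with a set $P_0$ of $n$ points and with lines
$\ell_1,\ldots,\ell_m$ in the plane over $\FF_q$. By enlarging the field we may
assume $h\geq10(m+n)^2$. The {\em completion} $M(\K)$ is the matroid of the set
of points $P_0\cup P'$. Put $V_0=k^{P_0}$. Since the lines $\ell_j$ acquire no
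new points, $\Pp(\K)$ is a subpresentation of $\Pp(M(\K))$. Therefore
\begin{equation}\label{lower}
\delta(\K)\preceq\delta(M(\K))\quad\text{over every field.}
\end{equation}
To prove the opposite inequality over $k=\FF_q$ we will degenerate
$\Pp(M(\K))$ into two successive extensions of $\Pp(\K)$.

For $b\in P_0$ put $\C_b=\C(F/b)\subset\C$. Its image $T_b$ in $T$ consists of
the functions on $P'$ that are constant along the lines through $b$. Let
$\bar T_b$ be its image in $\bar T=T/J$. The lines $L$ joining $b$ to the other
points of $P_0$ give pairwise non-proportional linear forms $\nu_L$ on $F/b$.
Let $O_L^b(d)\subset\C_b$ be the spaces of Lemma~\ref{tensor} for the vectors
$\nu_L^{p-1}$.

\begin{lemma}\label{pencils}
Let $B\subset P_0\setminus\{b\}$. Put $d_L=|L\cap B|$ if $L$ is ordinary and
$d_L=\max(2,|L\cap B|)$ otherwise. Then
$$\C_b\cap\Big(O(2)+\sum_{b'\in B}\C_{b'}\Big)\subset\sum_LO_L^b(d_L).$$
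\end{lemma}
\begin{proof}
By Lemma~\ref{tensor} it is enough to extend each probe of type $(d_L)$ on
$\C_b$ to a probe on $\C$ that vanishes on $O(2)$ and on the $\C_{b'}$. If
$b'\in L\cap B$ then $S(F/b)\cap S(F/b')=k\nu_L^{p-1}$. So in one of the slots
assigned to $L$ we can extend the functional so that it vanishes on $S(F/b')$.
If $b\notin\ell_j$ then $\lambda_j^{p-1}\notin S(F/b)$, and in two unused slots
we can extend the functionals so that they kill $j$. If $b\in\ell_j$ then $j$
is already killed in two slots.
\end{proof}

The cases $B=\emptyset$ and $B=\{b'\}$ give two useful consequences.
\begin{enumerate}
\item[(T1)] The space $T_b\cap J$ is spanned by the functions
$f^{p^i}\in J_{jid}$ such that $b\in\ell_j$ and $f$ is constant along the lines
through $b$.
\item[(T2)] If $b\neq b'$ lie on one listed line then
$\bar T_b\cap\bar T_{b'}=0$.
\end{enumerate}

A point $b\in\ell_j$ corresponds to a direction vector $v_b$ in chart $j$. For
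$d<p$ let $S_{jid}\subset V_0\otimes J_{jid}$ consist of the tensors
$\sum_{b\in\ell_j\cap P_0}b\otimes f_b^{p^i}$ for which there is one form $g$
of degree $d-2$, possibly zero, such that
\begin{equation}\label{derivative}
\partial_{v_b}f_b=g(y)\det(y,v_b)\quad\text{for all }b\in\ell_j\cap P_0.
\end{equation}
Choose a splitting $T=J\oplus\bar T$ and put
$$S=\bigoplus_{j,\,i,\,d<p}S_{jid}\oplus\bigoplus_{b\in P_0}b\otimes\bar T_b,
\qquad\Pp_1=\Pp(\K)[T,S].$$

\begin{lemma}\label{first}
We have $\delta(\Pp_1)=\delta(\K)$, and each of the subspaces
$T\oplus k\sigma_j$ is free in $\Pp_1$.
\end{lemma}
\begin{proof}
Let $U=U(\Pp(\K))$. We show that the structure map is injective, and that
$k[\sigma_j]\otimes T$ embeds in its cokernel. This suffices by
Lemma~\ref{extension}, which also shows that
$\mathbb L(k[\sigma_j]\otimes T)\rtimes k\sigma_j$ is the free Lie algebra on
$T\oplus k\sigma_j$. The structure map is a direct sum, and we treat the
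summands separately.

Consider $S_{jid}$. If all the $f_b$ in \eqref{derivative} are equal to one
$f$, then $\partial_vf=g\det(y,v)$ for two independent vectors $v$ and so for
all $v$. Euler's formula gives $d\cdot f=0$, whence $f=0$. Thus
$S_{jid}\cap(\sigma_j\otimes J_{jid})=0$. Let $U_j$ be the enveloping algebra
of $\g_j$. Since $U_j/(\sigma_j)$ is a free algebra, the map
$U_j\otimes S_{jid}\to U_j\otimes J_{jid}$ is injective modulo the central
regular element $\sigma_j$. Therefore it is injective, and $\sigma_j$ acts
injectively on its cokernel. By Lemma~\ref{retract}, $U$ is free over $U_j$. So
the map stays injective over $U$, and $k[\sigma_j]\otimes J_{jid}$ embeds in
the cokernel.

For $b\in P_0$ let $\chi_b:U\to k[s]$ send $b$ to $s$ and the other points to
zero. If $j'\neq j$, choose $b$ on $\ell_{j'}$ and not on $\ell_j$. Base change
by $\chi_b$ turns the same cokernel into $k[s]\otimes J_{jid}$ and
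$\sigma_{j'}$ into $s$. So $k[\sigma_{j'}]\otimes J_{jid}$ embeds as well.

Now consider the summand $\bar T$. Base change by $\chi_b$ turns its cokernel
into $k[s]\otimes\bar T/\bar T_b$. Taking two points $b$ on $\ell_j$ and using
(T2), we see that $k[\sigma_j]\otimes\bar T$ embeds in the cokernel.

An element of the kernel is a family $\xi_b\in U\otimes\bar T_b$ with
$\sum\xi_bb=0$, where $b$ multiplies the first factor on the right. If
$D\subset P_0$ spans a free subspace and $b\in D$, then reduction modulo
$\sum_{b'\notin D}\bar T_{b'}$ shows that
$$\xi_b\in U\otimes\Big(\bar T_b\cap\sum_{b'\notin D}\bar T_{b'}\Big).$$
Fix $b$. For each line $L$ joining $b$ to another point of $P_0$ take
$D=L\cap P_0$, omitting one point other than $b$ if $L$ is listed. This is
allowed by Lemma~\ref{retract}. Let $\tau\in\C_b$ represent an element common
to all the resulting intersections. By Lemma~\ref{pencils}, $\tau$ lies in the
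direct sum $\bigoplus_LO_L^b(n)$. The same lemma, applied to the set $D$ of a
given $L$, shows that the $L$-component of $\tau$ is zero if $L$ is ordinary
and lies in $O_L^b(2)\subset O(2)$ if $L$ is listed. Hence $\tau\in O(2)$ and
$\xi_b=0$.
\end{proof}

We can now prove the completion theorem.

\begin{theorem}\label{completion}
Over a field of characteristic $p$ we have $\delta(M(\K))=\delta(\K)$.
\end{theorem}
\begin{proof}
Let $\Pp(M(\K))=(V,R)$ over $k=\FF_q$. The quotient $V/V_0$ is the space of
functions on $P'$ modulo constants. So we can choose a splitting
$$V=V_0\oplus J_1\oplus\cdots\oplus J_{p-1}\oplus\bar T\oplus Q,$$
and we give the summands the weights $0,3,3^2,\ldots,3^{p+1}$. Put
$$S'=(T\otimes Q)\oplus\bigoplus_{j,i}\sigma_j\otimes J_{jip},
\qquad\Pp_2=\Pp_1[Q,S'].$$
By Lemma~\ref{constants}(2), $Q$ has a basis containing bases of all the
$J_{jip}$. Lemmas \ref{first} and \ref{extension} then give
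$\delta(\Pp_2)=\delta(\K)$. In view of \eqref{lower} and
Lemma~\ref{order}(2), it remains to show that the initial form of each nonzero
$r\in R$ is a relation of $\Pp_2$.

Every $\sigma_L$ lies in $V_0\oplus T$, so $r$ has no component in
$\Lambda^2Q$. If its component in $[T,Q]$ is nonzero then its initial form lies
in $[T,Q]$, as required. Otherwise
$$r=r_0+\sum_{b\in P_0}[b,\gamma_b]+\rho,\qquad
r_0\in\Lambda^2V_0,\quad\gamma_b\in T\oplus Q,\quad\rho\in\Lambda^2T.$$
Here $\rho$ is the restriction of $r$ to $P'$, so it is a cocycle. By
Proposition~\ref{cocycles} we can represent $r$ by a cocycle $r(x,y)$ that
equals $\sum(\kappa_{g_{ji}})^{p^i}$ on $P'\times P'$.

Suppose first that $\rho=0$, so that we may take all $g_{ji}=0$. Then $r$ is a
relation of $\K$ plus $\sum_b[b,\theta_b]$, where $\theta_b$ is a combination
of the $\sigma_L$ for the ordinary lines $L$ through $b$. Thus
$\gamma_b\in T_b$. If some $\gamma_b$ is nonzero then the initial form of $r$
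lies in $[S]$, by (T1). If all $\gamma_b$ are zero then each $\theta_b$ is a
multiple of the sum of all these $\sigma_L$. The sum of $\sigma_L$ over all the
lines through $b$ is $\one+qb=0$. Hence $\theta_b$ is a combination of the
$\sigma_j$ with $b\in\ell_j$, and $r$ is a relation of $\K$.

Now suppose that $\rho\neq0$. Let $d-2$ be the largest degree of the $g_{ji}$,
and let $g'_{ji}$ be their parts of this degree. Then $2\leq d\leq p$ and
$\rho\in\Lambda^2J_{<d}$, where $J_{<d}=J_1\oplus\cdots\oplus J_{d-1}$. Fix
$x_0\in P'$. Contracting $r$ with the functional $f\mapsto f(b)-f(x_0)$ shows
that $\gamma_b\equiv r(b,\cdot)$ modulo $J_{<d}$. The function $r(b,\cdot)$ on
$P'$ is determined modulo $T_b$ by the equations
$$r(b,y)-r(b,x)=r(x,y)\quad\text{for $x,y\in P'$ collinear with $b$.}$$
We solve them for one term $\kappa_g$ at a time, with $g$ homogeneous on chart
$j$. If $b\notin\ell_j$, a solution is $\kappa_g(b,y)$, which has degree at
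most $\deg g+1$. If $b\in\ell_j$, a solution is $f_b(y)=\kappa_g(\pi y,y)$,
where $\pi$ is a linear projection along $v_b$. This is a form of degree
$\deg g+2$ that satisfies \eqref{derivative}. Writing $f_{bji}$ for the form
that corresponds to $g'_{ji}$, we obtain
\begin{equation}\label{gamma}
\gamma_b\equiv\theta_b+\sum_{\ell_j\ni b}\sum_if_{bji}^{p^i}
\pmod{J_{<d}},\qquad\theta_b\in T_b.
\end{equation}

Let $d<p$. All terms of $\rho$ have weight less than $3^d$. If some $\theta_b$
has a component of weight greater than $3^d$, then the initial form of $r$ is
that of $\sum[b,\theta_b]$, and it lies in $[S]$ as before. If not, then by
(T1) and \eqref{gamma} the component of $r$ of weight $3^d$ comes from elements
of the spaces $S_{jid}$ that satisfy \eqref{derivative} with $g=g'_{ji}$. It is
nonzero since some $g'_{ji}$ is, so it is the initial form.

Let $d=p$. For $g=y_1^{a-1}y_2^{p-a-1}$ put
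$g^\sharp=-a^{-1}y_1^ay_2^{p-a}$, and extend this by linearity. Then
$\partial_vg^\sharp=g\det(y,v)$ for every $v$. So the form
$f_{bji}-(g'_{ji})^\sharp$ of degree $p$ has zero derivative along $v_b$. It is
therefore the $p$th power of a linear form, and it lies in $T$ along with its
Frobenius powers. By \eqref{gamma} the component of $r$ in $[V_0,Q]$ is
$$\sum_{j,i}\big[\sigma_j,((g'_{ji})^\sharp)^{p^i}\big].$$
This lies in $[S']$ and is nonzero by Lemma~\ref{constants}(2). So it is the
initial form, and the proof is complete.
\end{proof}

\begin{corollary}\label{transfer}
If $\delta(\K)=0$ over $\FF_p$ then $A(M(\K))$ is Koszul over every field of
characteristic $0$ or $p$. If $\delta(\K)\neq0$ over some field then
$A(M(\K))$ is not Koszul over that field.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{completion} and \eqref{lower} with Lemmas \ref{order} and
\ref{koszul}.
\end{proof}

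\begin{example}
Let $\K$ be a triangle, with three points and three lines. Its enveloping
algebra is a polynomial ring, so $\delta(\K)=t^3$. The completion consists of
the three vertices and the points off the sides. The partition into the
vertices and $P'$ has four parts, and no line meets more than two of them. So
$A(M(\K))$ is not quadratic by the criterion of \cite[Theorem 4.3]{DY}.
Theorem~\ref{completion} says that in characteristic $p$ this triangle accounts
for the whole defect: $\delta(M(\K))=t^3$.
\end{example}

\section{Configurations from linear equations}

From now on the field $k$ is arbitrary again.

\begin{definition}
A {\em board} consists of two disjoint finite nonempty sets $X,Y$ of {\em
letters}, a set $Z\subset X\times Y$ of {\em gates} $z=(x_z,y_z)$, and a finite
set of {\em wires}. Each wire $e$ is placed in a cell
$(x_e,y_e)\in(X\times Y)\setminus Z$ and is {\em attached} to some of the
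gates, written $e\sim z$. We require that $e\sim z$ only if $x_e=x_z$ or
$y_e=y_z$, and that the wires attached to one gate lie in different cells.
\end{definition}

Let $U^+=k\langle X\rangle\otimes k\langle Y\rangle$. Let $U^-$ be generated by
the letters, with the relations $[x,y]=0$ for the cells $(x,y)$ that are not
gates. Both presentations have defect zero by Lemma~\ref{extension}. A {\em
solution} of the board in $U^\pm$ is a family of elements $u_e\in U^\pm$ such
that for every gate $z$
\begin{equation}\label{gate}
\alpha_z+\beta_z=0,\quad\text{where}\quad
\alpha_z=\sum_{e\sim z,\ y_e=y_z}u_ex_e,\qquad
\beta_z=\sum_{e\sim z,\ x_e=x_z}u_ey_e.
\end{equation}

We associate a configuration $\K$ to a board. Let $Z'_e$ be the set of gates
$z\sim e$ with $y_z=y_e$, and $Z''_e$ the set of those with $x_z=x_e$. Fix
$r>\max(2,|Z|)$. The points of $\K$ are the letters, the gates, and the points
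of an $r\times r$ grid for each wire. The listed lines are as follows.
\begin{enumerate}
\item There is a line $\{x,y\}$ for each cell that is not a gate, and a line
$\{x_z,y_z,z\}$ for each gate.
\item Each row of the grid of $e$ lies on a line through $x_e$. Each gate of
$Z'_e$ lies on one of these lines, different gates on different lines.
\item The same holds for the columns, with $y_e$ and $Z''_e$.
\end{enumerate}
We refer to the lines in (2) and (3) as rows and columns.

\begin{lemma}\label{realize}
For every prime $p$ one can find effectively a configuration with exactly these
incidences in a plane over a finite field of characteristic $p$.
\end{lemma}
\begin{proof}
Work over $\overline\FF_p$. Choose the letters with no three collinear and draw
all the lines joining them. Then choose the gates one at a time, $z$ on the
line $x_zy_z$, and join $z$ to the other letters. With finitely many positions
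of $z$ excluded, $z$ lies on no other line drawn earlier, and each new line
avoids all earlier points and intersection points except its own letter. Among
the new lines are the rows and columns through $z$. None of them is needed
twice, because the wires attached to $z$ lie in different cells. Finally draw
the remaining rows and columns one at a time, with the same avoidance. A row
and a column of a wire then meet in a new point that lies on no third line.
\end{proof}

Let $c_e$ be the sum of the points of the grid of $e$. In this section let $T$
be spanned by the gates and the $c_e$, and let $S$ have the basis
\begin{equation}\label{basis}
(x_z+y_z)\otimes z,\qquad
x_e\otimes\Big(c_e+\sum_{z\in Z'_e}z\Big),\qquad
y_e\otimes\Big(c_e+\sum_{z\in Z''_e}z\Big).
\end{equation}
Let $\Pp^\pm$ be the extension of the presentation of $U^\pm$ by $T$ and $S$.

\begin{lemma}\label{sandwich}
We have $\delta(\Pp^-)\preceq\delta(\K)\preceq\delta(\Pp^+)$.
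\end{lemma}
\begin{proof}
Adding the relations $[x_e,\sigma_\ell]$ over the rows of $e$ gives the
commutator of the second tensor in \eqref{basis}, and the columns give the
third. So $\Pp^-$ is a subpresentation of $\Pp(\K)$, which proves the first
inequality.

Let $\Pp^\circ$ be obtained from $\Pp^-$ by adding the relations
$[x_z,y_z+z]$. It contains all the relations of the lines in (1). Giving weight
1 to the letters and weight 0 to $T$, we get
$\delta(\Pp^\circ)\preceq\delta(\Pp^+)$.

In each grid set aside one row and one column that contain no gate. The sums
$\sigma_\ell$ of the other rows and columns are independent modulo the space
$V^\circ$ of generators of $\Pp^\circ$. Let $T'$ be their span. Let $\Pp'$ be
the extension of $\Pp^\circ$ by $T'$ with the relations $[b,\sigma_\ell]$,
where $b$ is a letter or a gate on $\ell$. The corresponding relations of the
lines set aside are then relations of $\Pp'$ as well.

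If $z\in Z'_e$ then $x_e$ and $z$ span a free subspace for $\Pp^\circ$. Indeed,
keep $x_e$ and $z$, send $c_e$ to $-z$, and send the other generators to zero.
All the relations of $\Pp^\circ$ go to zero, because $x_e\neq x_z$ and no other
wire in the cell of $e$ is attached to $z$. The same holds for columns. By
Lemma~\ref{extension}, $\delta(\Pp')=\delta(\Pp^\circ)$.

Choose a complement $T''$ of $V^\circ\oplus T'$ in $k^{P_0}$ and give the three
summands the weights $0,1,2$. Let $\epsilon_1,\ldots,\epsilon_r$ be the images
of the standard basis in $G=k^r/k\one$. Each grid contributes $G\oplus G$ to
$T'$ and $G\otimes G$ to $T''$. A relation of $\K$ is a relation of $\Pp'$ plus
a sum $\sum[\sigma_\ell,f_\ell]$ over the rows and columns, where $f_\ell$ is a
combination of the grid points on $\ell$. The rows of one grid contribute
$$\sum_{i=1}^r\epsilon_i\otimes(\epsilon_i\otimes\bar f_i)$$
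to the component in $T'\otimes T''$, where $\bar f_i\in G$ is the class of
$f_\ell$ for the $i$th row. The columns and the other grids contribute to
independent summands. Since $r\geq3$, the tensors
$\epsilon_i\otimes\epsilon_i$ are linearly independent. So this component
vanishes only if every $f_\ell$ is constant, and then the relation belongs to
$\Pp'$, which is homogeneous for the weights. Thus all initial forms are
relations of $\Pp'[T'',T'\otimes T'']$. As $T'$ is free, this extension has the
defect of $\Pp'$. Hence $\delta(\K)\preceq\delta(\Pp')$.
\end{proof}

\begin{proposition}\label{board}
If the board has a nonzero solution in $U^-$ then $\delta(\K)\neq0$. If it has
no nonzero solution in $U^+$ then $\delta(\K)=0$.
\end{proposition}
\begin{proof}
We compute the kernel of the structure map of $\Pp^\pm$. Let $w_z,w'_e,w''_e$
be the coefficients of the tensors \eqref{basis} in an element of it. The
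coordinate $c_e$ gives $w'_ex_e+w''_ey_e=0$. Since $U^\pm$ is free over the
polynomial ring $k[x_e,y_e]$, this means that $w'_e=u_ey_e$ and
$w''_e=-u_ex_e$ for some $u_e$. The coordinate $z$ then gives
\begin{equation}\label{kernel}
w_z(x_z+y_z)+\alpha_zy_z-\beta_zx_z=0.
\end{equation}
A solution of the board satisfies \eqref{kernel} with $w_z=\beta_z$. So the
first claim follows from Lemmas \ref{extension} and \ref{sandwich}.

For the second claim we have to produce a nonzero solution of the board from a
nonzero solution of \eqref{kernel} in $U^+$. In the latter, some $u_e$ is
nonzero. A monomial of $U^+$ is a pair of words, one in $X$ and one in $Y$.
Define its {\em reduction} by shortening each run of equal letters to a single
letter, and its {\em sign} as $-1$ to the length of the first word. Put
$v_e=u_ex_ey_e$. Take the set of reductions of the monomials occurring in
$v_e$, and let $\bar v_e$ be the sum of its elements, each with its own sign.
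Then $\bar v_e=\bar u_ex_ey_e$, and some $\bar u_e$ is nonzero.

Fix a gate $z=(x,y)$. The elements $v_e$ with $e\sim z$ have no monomials in
common. Each of their monomials is $\mu x^a$ or $\mu y^a$, where $a\geq1$ and
neither word of $\mu$ ends in $x$ or $y$. The alternating sum of the
coefficients of $\mu x^iy^{a-i}$, $0\leq i\leq a$, vanishes on $U^+(x+y)$. So
by \eqref{kernel}, $\mu x^a$ occurs if and only if $\mu y^a$ does. Let $\Omega$
be the signed sum of the distinct reductions of these $\mu$. For the family
$\bar u_e$ we get $\bar\alpha_zy=\Omega y$ and $\bar\beta_zx=-\Omega x$. Thus
$\bar\alpha_z+\bar\beta_z=0$.
\end{proof}

\section{Koszul OS-algebras}

It remains to encode computations in boards. Let $B$ be a finite nonempty
alphabet and let $\vdash,\dashv$ be two further symbols. A {\em marked word} is
a word ${\vdash}w{\dashv}$ where $w$ is a nonempty word in $B$. Its subwords of
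length two, called {\em pairs}, are of three kinds: ${\vdash}b$, $bb'$ and
$b{\dashv}$. A {\em word system} consists of an equivalence relation on pairs
that preserves the kind, and a set of {\em forbidden} pairs that is a union of
classes and contains all the pairs $bb$. A finite nonempty set of marked words
is {\em live} if it is closed under replacing a pair by an equivalent one and
none of its words contains a forbidden pair.

The next lemma is a version of Caron's theorem \cite{Ca} on the termination of
length-preserving rewriting. We consider deterministic Turing machines started
on a blank one-sided tape, which they never leave on the left.

\begin{lemma}\label{machine}
From a Turing machine $\T$ one can construct a word system that has a live set
if and only if $\T$ halts.
\end{lemma}
\begin{proof}
We define a deterministic machine $\T'$ that works on a finite tape between two
end markers. A cell holds a symbol of $\T$, a flag bit and a clock bit. In one
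{\em round}, $\T'$ makes a step of $\T$ and sets the flag of the current cell.
It then goes right to the nearest cell with clock bit 0, changes this bit to 1,
goes left to the nearest flag, and clears it. (The nearest cell may be the
current one.) If $\T$ is in a halting state when a round is due, $\T'$ {\em
resets}: it goes to the right end, returns to the left end while clearing every
cell, and enters the initial state of $\T$. Any other attempt to cross a marker
stops $\T'$.

If $\T$ halts then $\T'$ runs forever on a sufficiently long blank tape.
Conversely, suppose that $\T'$ runs forever from some position, with arbitrary
contents of the tape. Each round uses up a clock bit, so there are infinitely
many resets. Between two consecutive complete resets lies a halting computation
of $\T$.

Describe a position by a marked word with one letter for each cell. The letter
records the contents of the cell, the parity of its place, and either the state
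of the head, if the head is there, or the side on which the head lies. Forbid
the pairs that occur in no description. The marked words without these pairs
are exactly the descriptions. A step of $\T'$ reads and changes a single pair,
formed by the letter of the head and its neighbor in the direction of the
attempted move (the right neighbor if there is no move). Let the steps generate
the equivalence relation. Forbid also the pairs at which $\T'$ stops, and then
all pairs equivalent to forbidden ones; the last operation does not change the
live sets.

From a word of a live set, $\T'$ runs forever. Conversely, the set of
descriptions of a given length from which $\T'$ runs forever is closed under
steps and, by determinism, under inverse steps. So it is live if it is not
empty.
\end{proof}

\begin{lemma}\label{words}
From a word system one can construct a board with the following properties over
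every field. If there is a live set then the board has a nonzero solution in
$U^-$. If the board has a nonzero solution in $U^+$ then there is a live set.
\end{lemma}
\begin{proof}
Put $X_0=\{x_a\mid a\in B\cup\{\vdash\}\}$,
$Y_0=\{y_c\mid c\in B\cup\{\dashv\}\}$ and
$U_0=k\langle X_0\rangle\otimes k\langle Y_0\rangle$. Take an unknown
$u_\epsilon$ for each class $\epsilon$ of pairs that are not forbidden. Write
$u_{ab}$ for the unknown of the class of $ab$, and put $u_{ab}=0$ if $ab$ is
forbidden. Consider the equations
\begin{equation}\label{slide}
\sum_au_{ab}x_a+\sum_cu_{bc}y_c=0\qquad(b\in B).
\end{equation}
For words $s,s'$ let $x_s\,y_{s'}$ denote the monomial that spells $s$ in $X_0$
and spells $s'$ backwards in $Y_0$. A family in $U_0$ can be written as
$$u_{ab}=\sum_{s,s'}(-1)^{|s|}\phi(s\,\underline{ab}\,s')\,x_s\,y_{s'},$$
where $\phi$ is a finitely supported function on words with one pair
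underlined. It is unchanged when the underlined pair is replaced by an
equivalent one, and it is zero when that pair is forbidden. The equations
\eqref{slide} say that, for $b\in B$,
$$\phi(s\,\underline{ab}\,c\,s')=\phi(s\,a\,\underline{bc}\,s'),\qquad
\phi(s\,\underline{ab})=0,\qquad\phi(\underline{bc}\,s')=0.$$

Start from a nonzero value of $\phi$ and slide the underlining in both
directions. We find that the word has the form $s_0\,\omega\,s'_0$, where
$\omega$ is a marked word containing the underlined pair, and that the value is
the same for all places of the underlining in $\omega$. With $s_0,s'_0$ fixed,
the marked words $\omega$ that give a nonzero value form a live set.

Conversely, given a live set, fix $b_0\in B$. Let $\phi$ be 1 on the words
$b_0\,\omega\,b_0$ with $\omega$ in the set and the underlining inside
$\omega$, and 0 otherwise. This is a nonzero solution of \eqref{slide}. Since
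the pairs $bb$ are forbidden, it has the following property.

\smallskip
$(**)$ {\em Both words of each monomial of $u_{ab}$ are nonempty. The first one
does not end in $x_a$, and the second one does not end in $y_b$.}
\smallskip

Now we build the board. For each $b\in B$ add letters $\xi_b\in X$ and
$\eta_b\in Y$ and the gate $(\xi_b,\eta_b)$. For each $\epsilon$ add letters
$\xi_\epsilon\in X$ and $\eta_\epsilon\in Y$ and a wire in the cell
$(\xi_\epsilon,\eta_\epsilon)$. For each term $u_\epsilon x_a$ or
$u_\epsilon y_c$ of equation $b$, continue this wire by two new wires to a
chain occupying the cells
$$(\xi_\epsilon,\eta_\epsilon),\ (\xi_\epsilon,\eta_b),\ (x_a,\eta_b)
\qquad\text{or}\qquad
(\xi_\epsilon,\eta_\epsilon),\ (\xi_b,\eta_\epsilon),\ (\xi_b,y_c)$$
respectively, and attach the last wire to the gate $(\xi_b,\eta_b)$.

Consecutive wires $e,e'$ of a chain are coupled as follows. If their cells are
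$(x,y)$ and $(x',y)$, add a new letter $y^*$ and the gates $(x,y^*)$ and
$(x',y^*)$. Attach $e$ to the first and $e'$ to the second. For each
$x''\in X_0\setminus\{x,x'\}$ add a wire in the cell $(x'',y^*)$, with unknown
$w_{x''}$, and attach it to both. The equations \eqref{gate} of the two gates
are
\begin{equation}\label{couple}
u_ey+\sum w_{x''}x''=0,\qquad u_{e'}y+\sum w_{x''}x''=0.
\end{equation}
If the cells are $(x,y)$ and $(x,y')$, do the same with $X$ and $Y$
interchanged. The result is a board.

The equations \eqref{couple} imply $u_e=u_{e'}$, and if $u_e=0$ they imply that
all $w_{x''}$ vanish. So a nonzero solution of the board in $U^+$ gives a
nonzero solution of \eqref{slide} in $U^+$. Since $U^+$ is a free right
$U_0$-module, there is one in $U_0$, and hence a live set.

Conversely, no gate lies in $X_0\times Y_0$, so $U_0\subset U^-$. Take a
solution of \eqref{slide} with property $(**)$ and assign $u_\epsilon$ to all
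the wires in the chains of $\epsilon$. In \eqref{couple} we can then write
$u_e=\sum v_{x''}x''$, by $(**)$. The letter $y$ there is some $\eta_b$ or
$\eta_\epsilon$, so it commutes with $X_0$ in $U^-$. Hence
$w_{x''}=-v_{x''}y$ solves \eqref{couple}. The other couplings are treated
symmetrically, and we obtain a nonzero solution in $U^-$.
\end{proof}

Putting the pieces together we obtain the main result.

\begin{theorem}\label{main}
Let $p$ be a prime. There is an algorithm that assigns to every Turing machine
$\T$ a simple matroid $M$ of rank $3$, together with a representation over a
finite field of characteristic $p$, with the following properties.
\begin{enumerate}
\item If $\T$ halts then $A(M)$ is not Koszul over any field.
\item If $\T$ does not halt then $A(M)$ is Koszul over every field of
characteristic $0$ or $p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemmas \ref{machine}, \ref{words} and \ref{realize} produce from $\T$ a word
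system, a board, and a configuration $\K$ with $n$ points and $m$ lines over a
finite field. Choose $h\geq10(m+n)^2$ so that $\FF_{p^h}$ contains this field,
and let $M=M(\K)$. If $\T$ halts, the board has a nonzero solution in $U^-$
over every field, and $\delta(\K)\neq0$ by Proposition~\ref{board}. If not, it
has no nonzero solution in $U^+$, and $\delta(\K)=0$ over $\FF_p$. Now apply
Corollary~\ref{transfer}.
\end{proof}

\begin{corollary}\label{undecidable}
Let $k$ be any field.
\begin{enumerate}
\item The set of simple matroids of rank $3$ whose OS algebra over $k$ is
Koszul is $\Pi^0_1$-complete. In particular it is neither decidable nor
recursively enumerable.
\item There is no computable function $f$ such that, for every simple matroid
$M$ of rank $3$ with $n$ points, linearity of the first $f(n)$ steps of the
minimal resolution of $k$ over $A(M)$ implies that $A(M)$ is Koszul.
\end{enumerate}
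\end{corollary}
\begin{proof}
Each step of the resolution can be computed over the prime field. So the
complement of the set in (1) is recursively enumerable, and
Theorem~\ref{main} gives completeness. A function as in (2) would make the set
decidable.
\end{proof}

\medskip
\noindent{\bf Remarks}
\begin{enumerate}
\item Quadraticity of $A(M)$ is decidable by linear algebra. So Koszulness
remains undecidable among quadratic OS algebras.
\item By Corollary~\ref{undecidable}, every recursively enumerable sufficient
condition misses infinitely many Koszul OS algebras of rank 3. This applies to
the existence of a quadratic Gr\"obner basis after a linear change of variables
over $\bar k$, and to being obtainable from supersolvable matroids by the
constructions of \cite{LLM}.
\item Apply Theorem~\ref{main} to a machine that searches for a contradiction
in ZFC. One gets a finite set of points in a finite plane whose OS algebra over
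$\mathbb Q$ is Koszul if and only if ZFC is consistent.
\item A completion has at most $m$ lines with two or three points, which is far
less than its number of points. By Hirzebruch's inequality \cite{Hi} it is not
representable over $\mathbb C$. We do not know whether the rational $K[\pi,1]$
property of complex arrangements is decidable.
\end{enumerate}

\end{document}
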